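\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\newcommand{\ASM}{\mathrm{ASM}}
\newcommand{\adj}{\mathrm{adj}}
\newcommand{\opp}{\mathrm{opp}}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\real}{\mathbb R}
\newcommand{\ints}{\mathbb Z}
\newcommand{\airy}{\mathcal A}
\newcommand{\varf}{\mathcal F}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\begin{document}
\title{Airy fluctuations of alternating sign matrices via a branching insertion algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{acj} it was conjectured that the boundary of the frozen corner of a uniformly random alternating sign matrix converges to the Airy$_2$ process. We prove this conjecture in a stronger form: at every point of the arctic curve other than its four points of tangency, the level lines converge jointly to the Airy line ensemble. The proof grows the matrix by a weighted branching insertion and, in a way that resembles the growth graph approach of Pei \cite{pei}, rewrites the weights as a local rule. This turns a classical enumeration formula into an exact moment generating function, which we combine with the characterisation of the Airy line ensemble due to Aggarwal and Huang \cite{ah}.
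\end{abstract}

\section{Introduction}
In \cite{acj} Ayyer, Chhita and Johansson conjectured that the path bounding the frozen corner of a large uniformly random alternating sign matrix (ASM) converges to the Airy$_2$ process. In this paper we prove the conjecture. We show that near any point of the arctic curve, except the four points where it touches the sides of the matrix, this path and the paths behind it converge jointly to the Airy line ensemble (Theorem \ref{thm:main}). In particular the frozen boundary has GUE Tracy--Widom fluctuations of order $n^{1/3}$ at every such point.

Uniform ASMs are equivalent to square ice with domain wall boundary conditions. If a matrix is instead weighted by $2^{\#\{\text{entries }-1\}}$, one obtains domino tilings of the Aztec diamond. That model is determinantal, and its Airy$_2$ limit is due to Johansson \cite{joh05}. For the stochastic six-vertex model there are other exact tools, see e.g.\ \cite{ach}. The uniform measure belongs to neither class.

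Its arctic curve was predicted by Colomo and Pronko \cite{cp10}, rederived by the tangent method in \cite{cs}, and established by Aggarwal \cite{agg}. At the points of tangency the limit is the GUE corners process \cite{gorin}. Away from them, it was proved in \cite{acj} that the maximum of the boundary path in the diagonal direction has GOE Tracy--Widom fluctuations. Colomo and Pronko \cite{cp24} conjectured a determinant formula for the probability of a frozen square, and derived from it the GUE law at the point where the boundary crosses the main diagonal; see also \cite{fr}. We do not use that formula, and we claim no priority for that one-point case. There is numerical evidence in \cite{ps24}. To our knowledge, neither the one-point law off the diagonal nor convergence as a process was known.

Our construction resembles one in Pei's work on weighted Robinson--Schensted algorithms \cite{pei}, which extends Fomin's growth diagrams. There an insertion has many possible outcomes, each with a weight. The weights are rewritten as a rule on a single box, which does not depend on where the box is and respects transposition. We give a similar rule for the insertion of a new outermost path into an ASM. The natural weight of this insertion depends on the two ends of the path. In local form it becomes the law of a two-sided random walk, and the point where the two sides meet can be moved one box at a time. Stroganov's doubly refined enumeration \cite{str} then computes an exponential moment of the distance between the frozen boundary and an independent random walk (Theorem \ref{thm:identity}).

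Probing the frozen boundary with an extra path is the principle of the tangent method \cite{cs,agg}, of which there are also multirefined versions \cite{dr}. Our identity is sharp enough to see the scale $n^{1/3}$. It is an analogue of Rains' identity for last passage percolation \cite{rains}, which was turned into tail bounds by Emrah, Janjigian and Sepp\"al\"ainen \cite{ejs}. From tail bounds we pass to a limit by the resampling methods of Corwin and Hammond \cite{ch}, see also \cite{dffstwz}. The main outside input is the theorem of Aggarwal and Huang \cite{ah}, which is used for a similar purpose in \cite{ach}. It determines the limit up to a random affine function, and our identity shows that this function is zero.

Section \ref{s:asm} recalls the path description of ASMs and the enumerations that we need. Section \ref{s:insertion} introduces the insertion algorithm and proves the exact identity. Section \ref{s:resample} collects the resampling estimates. We state the main theorem in Section \ref{s:main}, estimate the first path in Section \ref{s:first}, and complete the proof in Section \ref{s:proof}. Section \ref{s:more} gives two further limit laws.

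\section{Alternating sign matrices}\label{s:asm}
An ASM is a square matrix with entries in $\{0,1,-1\}$ such that in each row and column the nonzero entries alternate in sign and sum to $1$. Denote by $\ASM_n$ the set of ASMs of size $n$, and let $Z_n=|\ASM_n|$.

A \emph{path} is an integer-valued function on an interval of $\ints$ with increments in $\{0,1\}$. We interpolate paths linearly. For two paths we write $Y\prec X$ if
\begin{align}\label{eq:prec}
Y(t+1)\le X(t)\quad\text{and}\quad Y(t)\le X(t+1)-1
\end{align}
whenever the integers $t,t+1$ lie in both domains. Equivalently, $Y\le X$ at $t$ and $t+1$, with equality at no more than one of them. So the paths may touch, but may not cross or share a step. In particular $Y<X$ implies $Y\prec X$.

For $A\in\ASM_n$ let $r(i,j)=\sum_{i'\le i,\,j'\le j}A_{i'j'}$. The level lines of $r$ are
\begin{align*}
X_k(t)=\min\{i:r(i,i-t)\ge k\},\qquad 1\le k\le n,\quad |t|\le n-k,
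\end{align*}
where $(i,i-t)$ runs over positions of the matrix. This gives the standard bijection (see e.g.\ \cite{rr,behrend}) between $\ASM_n$ and families of osculating paths
\begin{align}\label{eq:family}
X_1\prec X_2\prec\dots\prec X_n,\qquad X_k(k-n)=k,\quad X_k(n-k)=n.
\end{align}
For example,
\begin{align*}
\begin{pmatrix}0&0&1&0\\0&1&-1&1\\1&0&0&0\\0&0&1&0\end{pmatrix}
\quad\longleftrightarrow\quad
\begin{array}{c|ccccccc}
t&-3&-2&-1&0&1&2&3\\\hline
X_1&1&1&2&2&3&3&4\\
X_2&&2&3&3&3&4&\\
X_3&&&3&4&4&&\\
X_4&&&&4&&&
\end{array}
\end{align*}
The top left $i\times j$ block of $A$ vanishes if and only if $X_1(i-j)>i$. Thus $X_1$ is the boundary of the frozen corner. We extend it to $\ints$ by $X_1(t)=1+\max(0,t)$ for $|t|\ge n-1$.

Let $u(A)$ and $w(A)$ be the numbers of zeros to the left of the $1$ in the first row and the last row respectively. Let $v(A)$ be the number of zeros above the $1$ in the first column. Summing over $\ASM_n$, define
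\begin{align*}
Z_n(x)=\sum x^{u(A)},\quad Z^\adj_n(x,y)=\sum x^{u(A)}y^{v(A)},\quad Z^\opp_n(x,y)=\sum x^{u(A)}y^{w(A)}.
\end{align*}
We use two classical results.

\begin{thm}[Zeilberger \cite{zeil}]\label{thm:refined}
For $n\ge1$,
\begin{align*}
Z_n(x)=Z_n\binom{3n-2}{n-1}^{-1}\sum_{j=0}^{n-1}\binom{n+j-1}{n-1}\binom{2n-j-2}{n-1}x^j.
\end{align*}
\end{thm}

\begin{thm}[Stroganov \cite{str}, see also \cite{behrend}]\label{thm:str}
For $n\ge1$,
\begin{align}
xyZ^\opp_{n+1}(x,y)&=(x+y-1)Z^\adj_{n+1}(x,y)+(1-x)(1-y)Z_n,\label{eq:adj}\\
(1-xy)Z_nZ^\opp_{n+1}(x,y)&=(1-x)yZ_{n+1}(x)Z_n(y)+x(1-y)Z_n(x)Z_{n+1}(y).\label{eq:opp}
\end{align}
\end{thm}

For instance $Z_2(x)=1+x$, $Z_3(x)=2+3x+2x^2$, and
\begin{align*}
Z_3^\adj&=2+2xy+x^2y+xy^2+x^2y^2,\\
Z_3^\opp&=x+y+x^2+xy+y^2+x^2y+xy^2.
\end{align*}

\section{A branching insertion algorithm}\label{s:insertion}
Let $Y_0(t)=\max(0,t)$. Given $A\in\ASM_n$, take any path $Y$ on $\ints$ with
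\begin{align}\label{eq:child}
Y_0\le Y\prec X_1.
\end{align}
By \eqref{eq:prec} we have $Y=Y_0$ for $|t|\ge n$. Hence $Y+1,X_1+1,\dots,X_n+1$ is a family \eqref{eq:family} of size $n+1$. We call the corresponding $A'\in\ASM_{n+1}$ a \emph{branch} of $A$. Every element of $\ASM_{n+1}$ is a branch of exactly one matrix, found by deleting its first path.

Fix $x,y\in(0,1)$ and give the branch $A'$ the weight $x^{u(A')}y^{v(A')}$. In terms of $Y$, the number $-u(A')$ is the last time at which $Y(t)=0$, and $v(A')$ is the first time at which $Y(t)=t$.

We now put this weight in local form. Let
\begin{align*}
p_-=1-x,\qquad p_+=y,\qquad \rho=\frac{xy}{(1-x)(1-y)},\qquad \omega=\frac{1-p_-}{1-p_+}.
\end{align*}
The old and new paths form a strip of boxes, the $t$th box being
\begin{align*}
\begin{array}{ccc}
X_1(t)&\longrightarrow&X_1(t+1)\\
\downarrow&&\downarrow\\
Y(t)&\longrightarrow&Y(t+1)
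\end{array}
\end{align*}
The relation \eqref{eq:prec} is a condition on one box. Put $e_t=Y(t+1)-Y(t)$. We mark a position $m\in\ints$, which plays the part of the inserted letter in \cite{pei}, and assign weights as follows.
\begin{enumerate}
\item A box with $t<m$ has weight $p_-^{e_t}(1-p_-)^{1-e_t}$.
\item The mark has weight $\rho^{Y(m)}$.
\item A box with $t\ge m$ has weight $p_+^{e_t}(1-p_+)^{1-e_t}$.
\end{enumerate}
For $m=0$, transposing the matrix and exchanging $x$ with $y$ interchanges the first and third cases and preserves the second.

The box weights are probabilities. They describe the random path $W_m$ on $\ints$ with $W_m(m)=0$, whose increments are independent Bernoulli variables of mean $p_-$ to the left of $m$ and $p_+$ to the right. The rule thus chooses a height $h$ with weight $\rho^h$ and proposes the path $h+W_m$. This path is admissible in every box precisely when $h\le G_m$, where
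\begin{align*}
G_m=\max\{h\in\ints:h+W_m\prec X_1\}.
\end{align*}
We have $-|m|\le G_m\le X_1(m)$, and
\begin{align}\label{eq:Gmin}
0\le\min_t\big(X_1(t)-W_m(t)\big)-G_m\le1.
\end{align}
Write $\E_W$ for expectation over the walk with $A$ fixed.

\begin{prop}\label{p:local}
For every $A\in\ASM_n$ and $m\in\ints$,
\begin{align}
\sum_{A'\text{ a branch of }A}x^{u(A')}y^{v(A')}&=\E_W\sum_{h=0}^{G_0}\rho^h,\label{eq:local}\\
\E_W\rho^{G_m}&=\omega^m\,\E_W\rho^{G_0}.\label{eq:move}
\end{align}
\end{prop}
\begin{proof}
Let $Y$ satisfy \eqref{eq:child}, with statistics $u,v$, and let $h=Y(0)$. The event $\max(h+W_0,Y_0)=Y$ says exactly that $h+W_0=Y$ on $[-u,v]$. On $[-u,0]$ the path $Y$ has $h$ increments equal to $1$, and on $[0,v]$ it has $h$ increments equal to $0$. The event therefore has probability
\begin{align*}
p_-^h(1-p_-)^{u-h}p_+^{v-h}(1-p_+)^h=x^uy^v\rho^{-h}.
\end{align*}
This includes the case $h=u=v=0$. Since $Y_0\prec X_1$, we have $\max(h+W_0,Y_0)\prec X_1$ if and only if $h\le G_0$. Summing over $Y$ gives \eqref{eq:local}.

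For \eqref{eq:move}, regard $G_m$ and $G_{m+1}$ as functions of the same increment sequence $(e_t)$. Then $G_{m+1}=G_m+e_m$. Moving the mark from $m$ to $m+1$ changes only the law of $e_m$, and for $e=0,1$,
\begin{align*}
\rho^e\,p_-^e(1-p_-)^{1-e}=\omega\,p_+^e(1-p_+)^{1-e}.
\end{align*}
Hence $\E_W\rho^{G_{m+1}}=\omega\,\E_W\rho^{G_m}$.
\end{proof}

From now on $A$ is uniform in $\ASM_n$ and independent of the walk.

\begin{thm}\label{thm:identity}
For all $x,y\in(0,1)$ and $m\in\ints$,
\begin{align}\label{eq:identity}
\E\rho^{G_m}=\omega^m\,\frac{(1-x)yZ_{n+1}(x)Z_n(y)+x(1-y)Z_n(x)Z_{n+1}(y)}{(1-xy)Z_n^2}.
\end{align}
\end{thm}
\begin{proof}
Sum \eqref{eq:local} over $A$ and multiply by $\rho-1=\frac{x+y-1}{(1-x)(1-y)}$. This gives
\begin{align*}
(\rho-1)Z^\adj_{n+1}(x,y)=Z_n\big(\E\rho^{G_0+1}-1\big).
\end{align*}
By \eqref{eq:adj} it follows that $\E\rho^{G_0}=Z^\opp_{n+1}(x,y)/Z_n$. Now apply \eqref{eq:opp} and \eqref{eq:move}.
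\end{proof}

For example, when $n=1$ we have $G_0=1$ with probability $(1-x)(1-y)$, and $G_0=0$ otherwise. So $\E\rho^{G_0}=x+y$, in agreement with \eqref{eq:identity}. Note that the theorem allows both $\rho<1$ and $\rho>1$. This is why it will control both tails.

\begin{prop}\label{p:asym}
Let $g(q)=1-\sqrt{1-q+q^2}$. Suppose that $p_-$ and $p_+$ depend on $n$ and tend to the same limit in $(0,1)$. Then for any integers $m=m(n)$,
\begin{align*}
\E\rho^{G_m}=(1+o(1))\exp\int_{p_-}^{p_+}\frac{ng(q)+mq}{q(1-q)}\,dq.
\end{align*}
\end{prop}
\begin{proof}
We have
\begin{align}\label{eq:logs}
\log\rho=\int_{p_-}^{p_+}\frac{dq}{q(1-q)},\qquad\log\omega=\int_{p_-}^{p_+}\frac{q\,dq}{q(1-q)},
\end{align}
so it is enough to treat $m=0$. Put $\kappa=j/n$ and
\begin{align*}
\phi(\kappa)=(1+\kappa)\log(1+\kappa)-\kappa\log\kappa+(2-\kappa)\log(2-\kappa)-(1-\kappa)\log(1-\kappa).
\end{align*}
The product of the two binomial coefficients inside the sum in Theorem \ref{thm:refined} is at most $e^{n\phi(\kappa)}$. By Stirling's formula it equals $(1+o(1))n^{-1}\chi(\kappa)e^{n\phi(\kappa)}$ locally uniformly in $\kappa\in(0,1)$, with $\chi$ positive and continuous.

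We have $\phi''<0$. The maximum $S(y)$ of $\phi(\kappa)+\kappa\log y$ is attained where $y(1-\kappa^2)=\kappa(2-\kappa)$, that is at $\kappa=g(y)/(1-y)\in(0,1)$. Laplace's method gives
\begin{align*}
Z_n(y)=(1+o(1))\,C_n\psi(y)e^{nS(y)},\qquad S'(y)=\frac{g(y)}{y(1-y)},
\end{align*}
locally uniformly in $y\in(0,1)$. Here $C_n$ does not depend on $y$, and $\psi$ is positive and continuous.

The right side of \eqref{eq:identity} is a sum of two positive terms. Keep $x=1-p_-$ fixed. At $y=p_-$ their sum is $1$, because then $\rho=1$. Changing $y$ from $p_-$ to $p_+$ multiplies each term by $(1+o(1))e^{n(S(p_+)-S(p_-))}$, which proves the claim.
\end{proof}

\section{Resampling the paths}\label{s:resample}
Fix $k$ and an interval $I$ of length $\ell\ge1$ with integer endpoints, contained in the domain of $X_{k+1}$. Let $\varf_{k,I}$ be generated by all values of all the paths, except those of $X_1,\dots,X_k$ in the interior of $I$. A \emph{bridge} is a uniformly random path on $I$ with given endpoints.

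By \eqref{eq:family}, conditionally on $\varf_{k,I}$ the first $k$ paths on $I$ are independent bridges conditioned on $X_1\prec\dots\prec X_k\prec X_{k+1}$. We call this the \emph{Gibbs property}. By \eqref{eq:prec}, the last of these relations is a pointwise upper bound on $X_k$.

The following monotonicity is well known in various forms, see e.g.\ \cite{agg}.

\begin{lem}\label{l:mono}
Let $\Omega$ be the set of tuples of paths $Y_1\prec\dots\prec Y_k$ on $I$ satisfying given bounds $\alpha_j(t)\le Y_j(t)\le\beta_j(t)$, some of which may be infinite. Define $\Omega'$ in the same way from bounds $\alpha'\ge\alpha$ and $\beta'\ge\beta$. If both sets are finite and nonempty, the uniform law on $\Omega'$ stochastically dominates that on $\Omega$.
\end{lem}
\begin{proof}
The path conditions and \eqref{eq:prec} are bounds on differences of two coordinates. They are therefore preserved by pointwise minima and maxima. So for an increasing set $E$, the minimum of an element of $\Omega\cap E$ and an element of $\Omega'$ lies in $\Omega$, and their maximum lies in $\Omega'\cap E$. The inequality $|P||Q|\le|P\wedge Q||P\vee Q|$ for subsets of a distributive lattice \cite{ad} gives $|\Omega\cap E||\Omega'|\le|\Omega||\Omega'\cap E|$.
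\end{proof}

For a function $Y$ on $I$, denote by $\overline Y$ its chord, the affine function with the same endpoint values.

\begin{lem}\label{l:chord}
Let $z\ge1$. Each of the following holds with conditional probability at least $1-4ke^{-z^2/4}$ given $\varf_{k,I}$.
\begin{description}
\item[(i)] $X_k\le\overline X_k+4kz\sqrt\ell$ throughout $I$.
\item[(ii)] If $X_{k+1}\ge\overline X_1+z\sqrt\ell$ throughout $I$, then $X_1\ge\overline X_1-4kz\sqrt\ell$ throughout $I$.
\end{description}
\end{lem}
\begin{proof}
For a bridge $Y$ on $[0,\ell]$, the process $(Y(j)-\overline Y(j))/(\ell-j)$ is a martingale. Its increments are at most $2/\ell$ in absolute value for $j\le\ell/2$. The maximal form of Azuma's inequality and time reversal give
\begin{align*}
\prob\big(\max|Y-\overline Y|\ge z\sqrt\ell\big)\le4e^{-z^2/4}.
\end{align*}
Call $k$ independent bridges \emph{good} if each stays at distance less than $z\sqrt\ell$ from its chord. This has probability at least $1-4ke^{-z^2/4}$, which we may assume is positive. Let $d=2\lceil z\sqrt\ell\rceil\le4z\sqrt\ell$.

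For (i), raise the endpoints of the $j$th path to those of $X_k+(j-1)d$, and remove the bound imposed by $X_{k+1}$. By Lemma \ref{l:mono} this raises the law. Good bridges with these endpoints are strictly ordered, so conditioning on the ordering can only increase the probability of being good. If the bridges are good, the $k$th lies below $\overline X_k+4kz\sqrt\ell$.

The hypothesis of (ii) is $\varf_{k,I}$-measurable. When it holds, lower the endpoints of the $j$th path to those of $X_1-(k-j)d$, and keep the bound imposed by $X_{k+1}$. This lowers the law. Good bridges are strictly ordered and lie strictly below $X_{k+1}$, so again they satisfy all the constraints. The first of them lies above $\overline X_1-4kz\sqrt\ell$.
\end{proof}

\section{The Airy line ensemble at the arctic curve}\label{s:main}
In our coordinates the top left quarter of the arctic curve is the graph of
\begin{align*}
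f(\tau)=1+\frac\tau2-\frac{\sqrt3}2\sqrt{1-\tau^2},\qquad-\tfrac12\le\tau\le\tfrac12.
\end{align*}
Its ends are points of tangency, and the other three quarters are obtained by rotating the matrix. The slope $f'$ increases from $0$ to $1$, and
\begin{align}\label{eq:legendre}
g(q)=\min_\tau\big(f(\tau)-q\tau\big),\qquad 0<q<1.
\end{align}

Fix $\tau\in(-\frac12,\frac12)$, put $p=f'(\tau)$, and define the scales
\begin{align*}
H=\left(\frac{p^2(1-p)^2}{2f''(\tau)}\right)^{1/3}n^{1/3},\qquad
N=\left(\frac{2p(1-p)}{f''(\tau)^2}\right)^{1/3}n^{2/3}.
\end{align*}
They are chosen so that
\begin{align}\label{eq:scales}
p(1-p)N=2H^2,\qquad f''(\tau)N^2=2nH.
\end{align}
Let $t_n$ be any integers with $\tau_n=t_n/n\to\tau$, and let $p_n=f'(\tau_n)$. The rescaled paths are
\begin{align*}
L^n_k(s)=\frac{nf(\tau_n)+p_nNs-X_k(t_n+Ns)}{H}.
\end{align*}
They satisfy $L^n_1\ge L^n_2\ge\cdots$. The first is defined on $\real$, and each of the others is defined on any given bounded interval once $n$ is large.

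The Airy line ensemble $\airy_1>\airy_2>\cdots$ is the stationary family of continuous random curves whose finite-dimensional distributions are determinantal with the extended Airy kernel \cite{ps02,ch}. Its top curve is the Airy$_2$ process. Our main result is the following.

\begin{thm}\label{thm:main}
Let $A$ be uniform in $\ASM_n$, and let $t_n/n\to\tau\in(-\frac12,\frac12)$. For all $k\ge1$ and $T>0$,
\begin{align*}
\big(L^n_1(s),\dots,L^n_k(s)\big)\longrightarrow\big(\airy_1(s)-s^2,\dots,\airy_k(s)-s^2\big)
\end{align*}
in law as $n\to\infty$, in the topology of uniform convergence on $[-T,T]$.
\end{thm}

We record what will be used about the limit. A sequence of continuous random curves $(L_k)_{k\ge1}$ on $\real$ has the \emph{Brownian Gibbs property} if the following holds for every $k$ and every compact interval. Given all other values of the curves, $L_1,\dots,L_k$ in the interior of the interval are independent Brownian bridges of variance $2$ per unit time, conditioned on $L_1>\dots>L_k>L_{k+1}$. In the next statement we have multiplied the curves of \cite{ah} by $\sqrt2$.

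\begin{thm}[Aggarwal--Huang \cite{ah}]\label{thm:ah}
Let $(L_k)_{k\ge1}$ have the Brownian Gibbs property. Suppose that for every $\epsilon>0$ there is $K$ such that
\begin{align*}
\prob\big(|L_1(s)+s^2|\le\epsilon s^2+K\big)\ge1-\epsilon\qquad\text{for all }s\in\real.
\end{align*}
Then $(L_k(s))_{k,s}$ has the law of $(\airy_k(s)-s^2+\xi s+\zeta)_{k,s}$, where $(\xi,\zeta)$ is a pair of real random variables independent of $\airy$.
\end{thm}

We also need three facts about the Airy$_2$ process. Here $F_2$ and $F_1$ are the GUE and GOE Tracy--Widom distribution functions, and $B$ is a standard two-sided Brownian motion independent of $\airy$.
\begin{description}
\item[(A1)] $\airy_1(0)$ has distribution function $F_2$ \cite{ps02}, and as $z\to\infty$ we have $1-F_2(z)\sim(16\pi z^{3/2})^{-1}e^{-4z^{3/2}/3}$, see e.g.\ \cite{bbd}.
\item[(A2)] $\prob(\sup_s(\airy_1(s)-s^2)\le z)=F_1(4^{1/3}z)$ \cite{joh03,cqr}.
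\item[(A3)] $\sup_s(\airy_1(s)-s^2-\sqrt2B(s))$ has the Baik--Rains distribution \cite{cfs}, which has mean zero \cite{br}.
\end{description}

\section{Estimates for the first path}\label{s:first}
In this section and the next, constants may depend on $\tau$, but not on the sequence $(t_n)$. We call the elements of $N^{-1}\ints$ lattice times. Rounding a time to a lattice time changes $L^n_k$ by at most $1/H$, and we do so without comment.

For a fixed $s_0$, replacing $t_n$ by $t_n+\lfloor s_0N\rfloor$ produces new curves $\hat L^n_k$. By Taylor's formula and \eqref{eq:scales},
\begin{align}\label{eq:recentre}
\hat L^n_k(s)=L^n_k(s_0+s)+s_0^2+2s_0s+o(1),
\end{align}
with a deterministic error bound that is uniform for bounded $s$.

For real $a\ne b$ we run the insertion with
\begin{align*}
m=t_n,\qquad p_-=p_n-aH/N,\qquad p_+=p_n-bH/N,
\end{align*}
and set
\begin{gather*}
V^n(s)=\frac{p_nNs-W_{t_n}(t_n+Ns)}H,\qquad M^n=\sup_{s\in\real}\big(L^n_1(s)-V^n(s)\big),\\
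\theta_n=-H\log\rho.
\end{gather*}
The mean of $V^n(s)$ is $as$ for $s\le0$ and $bs$ for $s\ge0$. By Donsker's theorem and \eqref{eq:scales}, $V^n-\E V^n$ converges in law to $\sqrt2B$.

\begin{prop}\label{p:scaled}
As $n\to\infty$ we have $\theta_n\to(b-a)/2$ and
\begin{align}\label{eq:mgf}
\E e^{\theta_nM^n}\longrightarrow e^{(b^3-a^3)/24}.
\end{align}
If $a<b$, there are also deterministic $c_n\in[a,b]$ such that
\begin{align}\label{eq:tilt}
\limsup_n\E\exp\Big(\theta_n\sup_{s\in\real}\big(L^n_1(s)-c_ns\big)\Big)\le e^{(b^3-a^3)/24}.
\end{align}
\end{prop}
\begin{proof}
Substitute $q=p_n-cH/N$. By \eqref{eq:legendre} and \eqref{eq:scales}, uniformly for $c$ between $a$ and $b$,
\begin{gather*}
\frac{dq}{q(1-q)}=-(1+o(1))\frac{dc}{2H},\\
n\big(g(q)+\tau_nq-f(\tau_n)\big)=-(1+o(1))\frac{n(q-p_n)^2}{2f''(\tau)}=-(1+o(1))\frac{Hc^2}4.
\end{gather*}
The first formula and \eqref{eq:logs} give the limit of $\theta_n$. Both formulas and Proposition \ref{p:asym} give
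\begin{align}\label{eq:centred}
\E\rho^{G_{t_n}-nf(\tau_n)}\longrightarrow\exp\int_a^b\frac{c^2}8\,dc=e^{(b^3-a^3)/24}.
\end{align}
By \eqref{eq:Gmin}, $nf(\tau_n)-G_{t_n}$ differs from $HM^n$ by at most $1$. Since $\rho\to1$, this proves \eqref{eq:mgf}.

Now let $a<b$, so that $\rho<1$. By \eqref{eq:logs}, $\omega=\rho^{q_n}$ for some $q_n$ between $p_+$ and $p_-$. Write $q_n=p_n-c_nH/N$. For fixed $A$ and any integer $t$, moving the mark to $t$ by \eqref{eq:move} gives
\begin{align*}
\E_W\rho^{G_{t_n}}=\omega^{t_n-t}\,\E_W\rho^{G_t}\ge\rho^{X_1(t)-q_n(t-t_n)}.
\end{align*}
For $t=t_n+Ns$ the right side is $\rho^{nf(\tau_n)}\exp(\theta_n(L^n_1(s)-c_ns))$. Take the supremum over $t$, average over $A$ and use \eqref{eq:centred}.
\end{proof}

Define
\begin{align*}
U^n=\sup_s\big(L^n_1(s)+3|s|\big),\qquad D^n=\sup_s\big(-V^n(s)-2|s|\big).
\end{align*}
Apply \eqref{eq:tilt} with $(a,b)=(-5,-3)$ to control $s\ge0$, and with $(a,b)=(3,5)$ to control $s\le0$. Markov's inequality gives an absolute constant $C$ such that
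\begin{align}\label{eq:U}
\limsup_n\prob(U^n\ge z)\le Ce^{-z},\qquad z>0.
\end{align}
Let $\lambda=8H^2/N=4p(1-p)$. By Hoeffding's lemma, the process
\begin{align*}
\exp\big(-\lambda(V^n(s)-\E V^n(s))-\lambda|s|\big)
\end{align*}
is a supermartingale along lattice times moving away from $0$ in either direction. Therefore
\begin{align}\label{eq:D}
\prob(D^n\ge z)\le2e^{-\lambda z}\qquad\text{if }|a|,|b|\le1.
\end{align}

These are upper bounds. To obtain lower bounds we first show that a curve cannot fall far between two times at which it is high. Put $\gamma=\sqrt N/H$, which does not depend on $n$. After rescaling, the inequalities of Lemma \ref{l:chord} are reversed and $\sqrt\ell$ becomes $\gamma\sqrt{|I|}$, where $|I|$ is the rescaled length.

\begin{lem}\label{l:between}
For all $k,T,\epsilon$ there is $C$ such that the following holds for each $h\in\real$ and all large $n$. With probability at least $1-\epsilon$, we have $L^n_k\ge h-C$ between any two lattice times in $[-T,T]$ at which $L^n_k\ge h$.
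\end{lem}
\begin{proof}
Consider the event that the first and last such times are $s_1<s_2$. It does not depend on the values of $L^n_k$ in $(s_1,s_2)$. On this event apply Lemma \ref{l:chord}(i) to $[s_1,s_2]$, with $z\ge1$ chosen so that $4ke^{-z^2/4}\le\epsilon$. The chord is at least $h$. Summing over $s_1,s_2$ proves the claim with $C=4kz\gamma\sqrt{2T}$.
\end{proof}

\begin{prop}\label{p:onepoint}
For every $\epsilon>0$ there is $K$ such that for all $s\in\real$,
\begin{align*}
\limsup_n\prob\big(|L^n_1(s)+s^2|>K\big)\le\epsilon.
\end{align*}
\end{prop}
\begin{proof}
Our constants do not depend on $(t_n)$, so by \eqref{eq:recentre} it suffices to treat $s=0$. The upper bound follows from \eqref{eq:U}.

For the lower bound take $(a,b)=(1,-1)$. Then $\theta_n\to-1$, and \eqref{eq:mgf} gives $\limsup_n\prob(M^n\le-z)\le e^{-z}$. Suppose that $M^n>-z$, $U^n<z$ and $D^n<z$. Then at some lattice time $s$,
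\begin{align*}
L^n_1(s)+2|s|>-2z\qquad\text{and}\qquad L^n_1(s)+3|s|<z.
\end{align*}
Hence $|s|<3z$ and $L^n_1(s)>-8z$. By \eqref{eq:U} and \eqref{eq:D} we can therefore choose $R\ge2$, depending only on $\epsilon$ and $\tau$, with the following property. For large $n$, with probability at least $1-\epsilon/8$, we have $L^n_1\ge-R$ at some lattice time in $[-R,R]$.

Apply this statement to the curves \eqref{eq:recentre} with $s_0=\pm2R$. With probability at least $1-\epsilon/4$ there are lattice times in $[-3R-1,3R+1]$, one on each side of $0$, at which $L^n_1\ge-8R^2-R-1$. Lemma \ref{l:between} now bounds $L^n_1(0)$ from below.
\end{proof}

\section{Convergence of all the paths}\label{s:proof}
We prove tightness, then the Brownian Gibbs property of the limits, and then identify them.

\begin{prop}\label{p:tight}
For all $k$ and $T$, the sequence $(L^n_k)_n$ is tight in $C([-T,T])$.
\end{prop}
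\begin{proof}
We first show that $\max_{[-T,T]}|L^n_k|$ is tight. It is enough to do so for large $T$. The upper bound follows from $L^n_k\le L^n_1\le U^n$. For the first curve, the lower bound follows from Proposition \ref{p:onepoint} and Lemma \ref{l:between}.

Consider the curve $L^n_{k+1}$, where $k\ge1$. Given $\epsilon$, take $K$ from Proposition \ref{p:onepoint} and $z\ge1$ with $4ke^{-z^2/4}\le\epsilon$. Let $T$ be so large that
\begin{align*}
T^2-2K-1>4kz\gamma\sqrt{2T+1},
\end{align*}
and let $I=[T,3T]$. With probability at least $1-3\epsilon-o(1)$, the curve $L^n_1$ is within $K$ of $-s^2$ at $s=T,2T,3T$. It then exceeds its chord at $2T$ by at least $T^2-2K-1$, so the conclusion of Lemma \ref{l:chord}(ii) fails. Hence with probability at least $1-4\epsilon-o(1)$ its hypothesis fails as well, and at some lattice time in $I$,
\begin{align*}
L^n_{k+1}\ge-9T^2-K-1-z\gamma\sqrt{2T+1}.
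\end{align*}
The same holds in $[-3T,-T]$. Lemma \ref{l:between} gives the lower bound on $[-T,T]$.

It remains to control the modulus of continuity of $L=L^n_k$. Let $\delta_j=2^j/N$ for $0\le j\le J$, where $\frac12<\delta_J\le1$. For $R\ge1$, apply Lemma \ref{l:chord}(i) on $[s-\delta_j,s+\delta_j]$ with $z=R\delta_j^{-1/6}$. It shows that
\begin{align}\label{eq:second}
L(s+\delta_j)-2L(s)+L(s-\delta_j)\le\eta_j:=12k\gamma R\,\delta_j^{1/3}
\end{align}
for all $j\le J$ and all $s\in\delta_j\ints\cap[-T-3,T+3]$, outside an event of probability at most
\begin{align*}
\sum_{j\le J}\frac{2T+7}{\delta_j}\,4k\exp\big(-R^2\delta_j^{-1/3}/4\big).
\end{align*}
This tends to $0$ as $R\to\infty$, uniformly in $n$.

Call $[i\delta_j,(i+1)\delta_j]$, $i\in\ints$, an interval of level $j$. Let $\mu_j$ be the largest absolute increment of $L$ over such an interval contained in $I_j=[-T-3\delta_j,T+3\delta_j]$. Take one of these intervals, with $j<J$. The nearest interval of level $j+1$ lying entirely to its left is contained in $I_{j+1}$. By \eqref{eq:second}, successive increments of level $j$ increase by at most $\eta_j$. So our increment is at most half the increment over that longer interval, plus $3\eta_j$. The nearest interval of level $j+1$ on the right gives the corresponding lower bound. Thus
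\begin{align*}
\mu_j\le\tfrac12\mu_{j+1}+3\eta_j.
\end{align*}
As $2^{1/3}<2$, downward induction gives $\mu_j\le C(R+\mu_J)\delta_j^{1/3}$. The variable $\mu_J$ is tight by the first part of the proof.

An interval of length at most $\frac12$ with lattice endpoints splits into at most two intervals of each level. Since $L$ is linear between lattice times, its H\"older norm of exponent $\frac13$ on $[-T,T]$ is tight. The Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

By a diagonal argument, every subsequence has a further subsequence along which all the curves converge jointly in law, locally uniformly. Let $(L_k)_{k\ge1}$ be such a limit.

\begin{prop}\label{p:gibbs}
The curves $(L_k)_{k\ge1}$ have the Brownian Gibbs property.
\end{prop}
\begin{proof}
If the rescaled endpoints of a bridge converge, then the rescaled bridge converges to a Brownian bridge of variance $2$ per unit time. This is the invariance principle for sampling without replacement \cite[Theorem 24.1]{bill}, together with \eqref{eq:scales}.

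We first show that $L_k(s)>L_{k+1}(s)$ almost surely for fixed $k$ and $s$. Condition on everything except the first $k$ curves in $(s-1,s+1)$. Put $h=L^n_{k+1}(s)$, and suppose that $|h|$ and $|L^n_k(s\pm1)|$ are at most $R$. Lower the endpoints of the $j$th curve to $L^n_k(s\pm1)-(j-1)\lceil H\rceil/H$. Replace the constraint imposed by $L^n_{k+1}$ with the single condition that the $k$th curve be at least $h$ at time $s$. By Lemma \ref{l:mono}, these changes can only increase the probability that the $k$th curve is at most $h+\epsilon$ at time $s$.

The new law is that of independent bridges conditioned on an event whose probability, for large $n$, is at least some $c(k,R)>0$. Without the conditioning, the $k$th bridge lies in $[h,h+\epsilon]$ at time $s$ with probability at most $\epsilon+o(1)$. Both bounds follow from the invariance principle, and are uniform in the data by compactness. So the conditional probability that $L^n_k(s)\le h+\epsilon$ is at most $(\epsilon+o(1))/c(k,R)$. Let $n\to\infty$, then $\epsilon\to0$, and then $R\to\infty$ using Proposition \ref{p:tight}.

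Now fix $k$ and a compact interval $I$. By Skorokhod's theorem we may assume that the curves converge almost surely. The endpoints of the first $k$ curves on $I$ converge, the curve $L^n_{k+1}$ converges uniformly on $I$, and the limiting endpoints of all $k+1$ curves are strictly ordered.

For independent Brownian bridges with these data, consider the smallest signed gap over $I$ between consecutive curves, including the gap to $L_{k+1}$. It is positive with positive probability. It is zero with probability zero. Indeed, a bridge is the sum of a Gaussian multiple of a tent function and an independent process, and given everything else, at most one value of that multiple makes its minimal gap to the next curve zero.

The discrete constraints hold when all gaps are positive and fail when some gap is negative. Hence the conditional laws given by the Gibbs property converge weakly to the law of the conditioned Brownian bridges. Test the Gibbs property against the product of a bounded continuous function of the resampled curves and a bounded continuous function of the remaining data. Bounded convergence gives the Brownian Gibbs property.
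\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{p:onepoint} and \ref{p:gibbs}, any subsequential limit satisfies the hypotheses of Theorem \ref{thm:ah}. So we may write
\begin{align*}
L_k(s)=\airy_k(s)-s^2+\xi s+\zeta,
\end{align*}
with $(\xi,\zeta)$ independent of $\airy$. We have to show that $\xi=\zeta=0$ almost surely.

\begin{enumerate}
\item \emph{$\xi=0$.} By Proposition \ref{p:onepoint}, the family $(L_1(s)+s^2)_{s\in\real}$ is tight. As $\airy_1$ is stationary, the family $(\xi s)_{s\in\real}$ is tight too. This forces $\xi=0$.

\item \emph{$\zeta\le0$.} Take $(a,b)=(-\theta,\theta)$ with $\theta>0$. Since $M^n\ge L^n_1(0)$, Fatou's lemma and \eqref{eq:mgf} give
\begin{align*}
\E e^{\theta\zeta}\;\E e^{\theta\airy_1(0)}\le e^{\theta^3/12}.
\end{align*}
By (A1) there is $c>0$ such that for large $\theta$,
\begin{align*}
\E e^{\theta\airy_1(0)}\ge e^{\theta^3/4}\big(1-F_2(\theta^2/4)\big)\ge c\,\theta^{-3}e^{\theta^3/12}.
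\end{align*}
Thus $\E e^{\theta\zeta}=O(\theta^3)$ as $\theta\to\infty$, and so $\zeta\le0$ almost surely.

\item \emph{$\E\zeta\ge0$.} Take $(a,b)=(\theta,-\theta)$ with $0<\theta\le1$. We have
\begin{align*}
L^n_1(s)-V^n(s)\le U^n+D^n-|s|\qquad\text{and}\qquad M^n\ge L^n_1(0).
\end{align*}
By \eqref{eq:U}, \eqref{eq:D} and Proposition \ref{p:onepoint}, the location of the supremum defining $M^n$ is tight. Since $V^n$ is independent of $L^n_1$, it follows that $M^n$ converges in law along our subsequence to $\zeta+S_\theta$, where
\begin{align*}
S_\theta=\sup_s\big(\airy_1(s)-s^2-\sqrt2B(s)+\theta|s|\big).
\end{align*}
For $0\le\theta\le1$ we have
\begin{align*}
\airy_1(0)\le S_\theta\le\sup_s\big(\airy_1(s)-s^2+2|s|\big)+\sup_s\big(-\sqrt2B(s)-|s|\big).
\end{align*}
Both bounds are integrable. For the first supremum this follows from (A2) and stationarity, by completing the square on each half-line.

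Fatou's lemma and \eqref{eq:mgf} give $\E e^{-\theta(\zeta+S_\theta)}\le e^{-\theta^3/12}\le1$. In particular $\zeta$ is integrable, and Jensen's inequality gives $\E\zeta+\E S_\theta\ge0$. As $\theta\downarrow0$, dominated convergence and (A3) give $\E S_\theta\to\E S_0=0$. Hence $\E\zeta\ge0$.
\end{enumerate}
The last two steps give $\zeta=0$. All subsequential limits therefore have the asserted law.
\end{proof}

\section{More limit laws}\label{s:more}
The probability that a given rectangle in the corner is frozen is known as the emptiness formation probability. Theorem \ref{thm:main} gives its limit for every aspect ratio.

\begin{cor}
Let $i_n,j_n$ be positive integers such that
\begin{align*}
\frac{i_n-j_n}n\to\tau\in\left(-\tfrac12,\tfrac12\right),\qquad\frac{nf((i_n-j_n)/n)-i_n}H\to z\in\real.
\end{align*}
Then the proportion of matrices in $\ASM_n$ whose top left $i_n\times j_n$ block vanishes tends to $F_2(z)$.
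\end{cor}
\begin{proof}
Take $t_n=i_n-j_n$. The event is $X_1(t_n)>i_n$, that is $L^n_1(0)<z+o(1)$. Apply Theorem \ref{thm:main} and (A1).
\end{proof}

For squares we have $f(0)=1-\frac{\sqrt3}2$ and $H=2^{-4/3}3^{-1/6}n^{1/3}$, which is the scaling found in \cite{cp24}. We can also bring a line of any slope up to the frozen boundary.

\begin{cor}
Let $p\in(0,1)$, and let $H$ correspond to the point $\tau$ with $f'(\tau)=p$. Then for every $z\in\real$,
\begin{align*}
\prob\left(\frac{ng(p)-\min_t(X_1(t)-pt)}H\le z\right)\longrightarrow F_1(4^{1/3}z).
\end{align*}
\end{cor}
\begin{proof}
Take $t_n=\lfloor n\tau\rfloor$, so that $p_n=p+O(1/n)$. For either slope the minimum is attained in $[-n,n]$. By \eqref{eq:legendre} the random variable in the statement therefore equals $\sup_sL^n_1(s)+O(1/H)$. By \eqref{eq:U} and Proposition \ref{p:onepoint}, the location of this supremum is tight. Apply Theorem \ref{thm:main} and (A2).
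\end{proof}

The case $p=\frac12$ is the theorem of \cite{acj}, which was proved there by passing to totally symmetric self-complementary plane partitions.

\begin{thebibliography}{99}
\bibitem{agg} A. Aggarwal. Arctic boundaries of the ice model on three-bundle domains. \emph{Invent. Math.} 220 (2020).
\bibitem{ach} A. Aggarwal, I. Corwin and M. Hegde. Scaling limit of the colored ASEP and stochastic six-vertex models. arXiv:2403.01341.
\bibitem{ah} A. Aggarwal and J. Huang. Strong characterization for the Airy line ensemble. arXiv:2308.11908.
\bibitem{ad} R. Ahlswede and D. E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).
\bibitem{acj} A. Ayyer, S. Chhita and K. Johansson. GOE fluctuations for the maximum of the top path in alternating sign matrices. \emph{Duke Math. J.} 172 (2023).
\bibitem{bbd} J. Baik, R. Buckingham and J. DiFranco. Asymptotics of Tracy--Widom distributions and the total integral of a Painlev\'e II function. \emph{Comm. Math. Phys.} 280 (2008).
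\bibitem{br} J. Baik and E. M. Rains. Limiting distributions for a polynuclear growth model with external sources. \emph{J. Stat. Phys.} 100 (2000).
\bibitem{behrend} R. E. Behrend. Multiply-refined enumeration of alternating sign matrices. \emph{Adv. Math.} 245 (2013).
\bibitem{bill} P. Billingsley. \emph{Convergence of Probability Measures}. Wiley, 1968.
\bibitem{cfs} S. Chhita, P. L. Ferrari and H. Spohn. Limit distributions for KPZ growth models with spatially homogeneous random initial conditions. \emph{Ann. Appl. Probab.} 28 (2018).
\bibitem{cp10} F. Colomo and A. G. Pronko. The limit shape of large alternating sign matrices. \emph{SIAM J. Discrete Math.} 24 (2010).
\bibitem{cp24} F. Colomo and A. G. Pronko. Evaluation of integrals for the emptiness formation probability in the square-ice model. \emph{Nuclear Phys. B} 1004 (2024), 116565.
\bibitem{cs} F. Colomo and A. Sportiello. Arctic curves of the six-vertex model on generic domains: the tangent method. \emph{J. Stat. Phys.} 164 (2016).
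\bibitem{ch} I. Corwin and A. Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} 195 (2014).
\bibitem{cqr} I. Corwin, J. Quastel and D. Remenik. Continuum statistics of the Airy$_2$ process. \emph{Comm. Math. Phys.} 317 (2013).
\bibitem{dr} B. Debin and P. Ruelle. Factorization in the multirefined tangent method. \emph{J. Stat. Mech.} (2021).
\bibitem{dffstwz} E. Dimitrov, X. Fang, L. Fesser, C. Serio, C. Teitler, A. Wang and W. Zhu. Tightness of Bernoulli Gibbsian line ensembles. \emph{Electron. J. Probab.} 26 (2021).
\bibitem{ejs} E. Emrah, C. Janjigian and T. Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. arXiv:2004.04285.
\bibitem{fr} I. Fischer and M. Reibnegger. A new antisymmetrizer-to-determinant formula and a conjecture of Colomo and Pronko. arXiv:2608.24548.
\bibitem{gorin} V. Gorin. From alternating sign matrices to the Gaussian unitary ensemble. \emph{Comm. Math. Phys.} 332 (2014).
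\bibitem{joh03} K. Johansson. Discrete polynuclear growth and determinantal processes. \emph{Comm. Math. Phys.} 242 (2003).
\bibitem{joh05} K. Johansson. The arctic circle boundary and the Airy process. \emph{Ann. Probab.} 33 (2005).
\bibitem{pei} Y. Pei. A symmetry property for $q$-weighted Robinson--Schensted and other branching insertion algorithms. arXiv:1306.2208.
\bibitem{ps02} M. Pr\"ahofer and H. Spohn. Scale invariance of the PNG droplet and the Airy process. \emph{J. Stat. Phys.} 108 (2002).
\bibitem{ps24} M. Pr\"ahofer and H. Spohn. Domain wall fluctuations of the six-vertex model at the ice point. \emph{J. Phys. A} 57 (2024).
\bibitem{rains} E. M. Rains. A mean identity for longest increasing subsequence problems. arXiv:math/0004082.
\bibitem{rr} D. P. Robbins and H. Rumsey. Determinants and alternating sign matrices. \emph{Adv. Math.} 62 (1986).
\bibitem{str} Yu. G. Stroganov. Izergin--Korepin determinant at a third root of unity. \emph{Theoret. and Math. Phys.} 146 (2006).
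\bibitem{zeil} D. Zeilberger. Proof of the refined alternating sign matrix conjecture. \emph{New York J. Math.} 2 (1996).
\end{thebibliography}
\end{document}
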